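\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{hidelinks}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Oseen vortices in exterior domains]
{The inhomogeneous Navier-Stokes equations in planar exterior domains: uniform bounds and global stability of Oseen vortices of arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
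The large-time behavior of two-dimensional viscous incompressible flows with circulation at infinity is studied in an exterior domain with the no-slip condition, and in the whole plane. For constant density in an exterior domain, convergence to the Lamb-Oseen vortex was known under a smallness condition on the circulation. We remove this condition, and we allow at the same time a rough density with large variations. We first show that every finite-energy perturbation of an Oseen vortex stays bounded in $L^2$ for all time. The proof interpolates the energy between the dissipation and a negative-order norm of the momentum, which is estimated together with the energy. We then show that the perturbation tends to zero. If it is initially in $L^q$ with $1<q<2$, and the density perturbation is sufficiently integrable, it decays at the heat rate $t^{-(1/q-1/2)}$. The results hold for every weak solution, and no quantity is assumed to be small.
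\end{abstract}

\maketitle

\section{Introduction}

Planar viscous flows tend to organize themselves into vortices, and a flow with nonzero circulation is expected to end up as a single spreading vortex. We study whether this remains true in the presence of obstacles and of density variations. The model is the inhomogeneous incompressible Navier-Stokes system
\begin{equation}\label{INS}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)-\Delta u+\nabla P=0,\\
&\dv u=0,
\end{aligned}\right.
\end{equation}
for the density $\rho>0$, the velocity $u\in\R^2$ and the pressure $P$, with the viscosity normalized to one. The fluid occupies a domain $\Omega$, which is either $\R^2$ or an exterior domain with smooth compact boundary. We impose
\begin{equation}\label{IC}
u|_{\partial\Omega}=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
The classical Navier-Stokes equations correspond to $\rho\equiv1$. In the whole plane they have the self-similar solutions $\alpha\Theta$, $\alpha\in\R$, where
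\begin{equation}\label{Oseen}
\Theta(t,x)=\frac{x^\perp}{2\pi|x|^2}\Big(1-e^{-\frac{|x|^2}{4t}}\Big),\qquad
\curl\Theta=G(t,x)=\frac1{4\pi t}e^{-\frac{|x|^2}{4t}}.
\end{equation}
These are the Lamb-Oseen vortices. The number $\alpha$ is the circulation at infinity, and $|\alpha|$ is the Reynolds number of the vortex. The kinetic energy is infinite unless $\alpha=0$.

For $\rho\equiv 1$ and $\Omega=\R^2$, solutions with integrable vorticity converge to $\alpha\Theta$. This was shown by Giga and Kambe \cite{GK} for small data, by Carpio \cite{Ca} for small circulation, and by Gallay and Wayne \cite{GW} in general. A companion result is that $\alpha G$ is the only solution of the vorticity equation issuing from the point vortex $\alpha\delta_0$; see \cite{GW,GGL}, and \cite{GG} for general measures. The proofs for large $\alpha$ rest on the maximum principle for the vorticity.

In an exterior domain the boundary creates vorticity of both signs, and that principle is lost. For finite-energy flows, decay was obtained by Borchers and Miyakawa \cite{BM} and by Kozono and Ogawa \cite{KO}. Global solutions with infinite energy were constructed by Kozono and Yamazaki \cite{KY}. Iftimie, Karch and Lacave \cite{IKL} proved convergence to $\alpha\Theta$ for $L^2$ perturbations when $|\alpha|$ is small. Gallay and Maekawa \cite{GM} obtained the rate $t^{-(1/q-1/2)}$ for arbitrarily large perturbations in $L^2\cap L^q$, under a smallness condition on $|\alpha|$ that does not depend on the perturbation. Maekawa \cite{Ma} treated $L^2$ perturbations of small solutions in weak $L^2$. For arbitrary $\alpha$, it is shown in \cite{GM} that the energy of the perturbation is $O(\log t)$. A small circulation is also required in the related small-obstacle limit of Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL}.

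For variable density, we refer to \cite{AKM,Li,DM,CDSV} for the existence and regularity of finite-energy solutions. Here vorticity is created inside the fluid, by a density which is only transported and has no dissipation. Rodrigues \cite{Ro} proved that, in the whole plane, Oseen vortices of any circulation are asymptotically stable under small, regular and localized perturbations of the density and of the vorticity.

These works leave open the following question: does an Oseen vortex of \emph{large} circulation attract all of its finite-energy perturbations in an exterior domain? To our knowledge, even the boundedness of the perturbation in $L^2$ was not known, already for constant density. The same question arises in the whole plane when the density variation is large.

We answer both questions affirmatively. The starting point is an idea used by Li, Ni, Shou and Wang \cite{LNSW} for an inhomogeneous fluid-particle system near equilibrium. They include a negative-order norm of the solution in the \emph{a priori} estimates, interpolate the energy between this norm and the dissipation, and use the resulting bound to control the negative norm itself. No decay of the density is needed. Their argument builds on Guo and Wang \cite{GuW} and Sohinger and Strain \cite{SS}, and is related to the Fourier splitting method \cite{Sc,Wi}. We show that, for \eqref{INS}, a loop of this kind closes without any smallness.

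\subsection{Main results}

Let $C^\infty_{c,\sigma}(\Omega)$ be the space of smooth, compactly supported, divergence-free fields in $\Omega$. Its closures in $L^2$ and $H^1$ are denoted by $H$ and $V$. Fix an open disk $B_{R_0}$, centered at the origin and containing $\R^2\setminus\Omega$. Fix also a smooth radial function $0\le\chi\le1$ with $\chi=0$ in $B_{R_0}$ and $\chi=1$ outside $B_{2R_0}$. As in \cite{GM}, we use the truncated vortex
\[
\Phi(t,x):=\chi(x)\Theta(t,x),
\]
which is divergence free and vanishes near $\partial\Omega$. We assume that
\begin{gather}
u_0=\alpha\Phi(1)+v_0,\qquad \alpha\in\R,\quad v_0\in H,\label{A1}\\
0<\rho_*\le\rho_0\le\rho^*<\infty,\qquad \rho_0-1\in L^r(\Omega)\quad\text{for some }2<r<\infty.\label{A2}
\end{gather}

A pair $(\rho,u)$ is called a \emph{weak solution} of \eqref{INS}--\eqref{IC} if the following conditions hold.
\begin{itemize}
\item $u-\alpha\Phi(1+t)\in L^\infty(0,T;H)\cap L^2(0,T;V)$ for every $T<\infty$.
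\item $\rho$ is weakly$^*$ continuous in time, $\rho(0)=\rho_0$, the first equation of \eqref{INS} holds in distributions, $\rho_*\le\rho\le\rho^*$, and $\|\rho(t)-1\|_{L^r}\le\|\rho_0-1\|_{L^r}$.
\item For every $\varphi\in C^\infty_{c,\sigma}(\Omega)$ and almost every $t>0$,
\begin{equation}\label{weak}
\int_\Omega(\rho u)(t)\cdot\varphi\dd x=\int_\Omega\rho_0u_0\cdot\varphi\dd x+\int_0^t\!\!\int_\Omega(\rho u\otimes u-\nabla u):\nabla\varphi\dd x\dd\tau .
\end{equation}
\end{itemize}
The bounds on $\rho$ are the usual ones given by transport theory \cite{DL}. No energy inequality is assumed. We measure the distance to the vortex by the scale-invariant quantity
\[
\mathcal X(t):=\|u(t)-\alpha\Theta(t)\|_{L^2(\Omega)}+t^{\frac12}\|\nabla u(t)-\alpha\nabla\Theta(t)\|_{L^2(\Omega)} .
\]

The first theorem removes the logarithmic growth from the energy estimate.

\begin{thm}[Uniform bounds]\label{T1}
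Assume \eqref{A1}--\eqref{A2}. Then \eqref{INS}--\eqref{IC} has a weak solution. Every weak solution satisfies, after modification on a null set of times, $u-\alpha\Phi(1+t)\in C((0,\infty);V)$ and
\begin{equation}\label{main1}
\sup_{t\ge1}\mathcal X(t)<\infty .
\end{equation}
\end{thm}

These bounds lead to our main result.

\begin{thm}[Global stability]\label{T2}
Assume \eqref{A1}--\eqref{A2}, with arbitrary $\alpha\in\R$. Then every weak solution of \eqref{INS}--\eqref{IC} satisfies
\begin{equation}\label{main2}
\lim_{t\to\infty}\mathcal X(t)=0 .
\end{equation}
\end{thm}

For better localized data there is a rate of convergence.

\begin{thm}[Decay rates]\label{T3}
Assume in addition that $v_0\in L^q(\Omega)$, where $1<q<2$ and $\mu:=\frac1q-\frac12<\frac1r$. Then, for every weak solution, there is a constant $C$ such that
\begin{equation}\label{main3}
\mathcal X(t)\le Ct^{-\mu},\qquad t\ge1 .
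\end{equation}
\end{thm}

\begin{rem}
For $\rho_0\equiv1$, Theorems \ref{T2} and \ref{T3} extend the convergence theorem of \cite{IKL} and the decay estimate of \cite{GM} from small to arbitrary circulation. Every $q\in(1,2)$ is then allowed, and $\mu$ is the exponent in the $L^q$--$L^2$ estimate for the heat equation. For $\Omega=\R^2$, the theorems give a global counterpart, in different norms, of the local result in \cite{Ro}.
\end{rem}

\begin{rem}
Suppose that a divergence-free field $u_0$ vanishes on $\partial\Omega$ and at infinity, and that $\curl u_0\in L^2$ has bounded support. Then \eqref{A1} holds with $\alpha=\int\curl u_0\dd x$, and $v_0=O(|x|^{-2})$ belongs to $L^q$ for all $q\in(1,2)$. Assumption \eqref{A2} allows density patches of finite area with any positive density ratio.
\end{rem}

\begin{rem}
By the Gagliardo-Nirenberg inequality, \eqref{main2} implies $t^{\frac12-\frac1p}\|u(t)-\alpha\Theta(t)\|_{L^p(\Omega)}\to0$ for $2\le p<\infty$. By scaling, it also says that the flows $\eps^{-1}u(\eps^{-2}t,\eps^{-1}x)$ in $\eps\Omega$ converge to $\alpha\Theta$ as $\eps\to0$. Thus the small-obstacle limit of \cite{ILL} holds for any circulation in the case of zero initial vorticity.
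\end{rem}

\begin{rem}
The constant in \eqref{main3} comes from a compactness argument and is not explicit. We do not address uniqueness for variable density, and the proofs do not need it.
\end{rem}

\subsection{Difficulties, strategies and novelty}

Let $v=u-\alpha\Phi$. The energy balance for $v$ contains the term $\alpha\int\rho\,(v\cdot\nabla\Phi)\cdot v\dd x$. It has the same scaling as the dissipation and cannot be absorbed when $|\alpha|$ is large. Comparing $u$ with a frozen vortex, as in \cite{GM}, gives only
\begin{equation}\label{i1}
\|v(t)\|_{L^2}^2+\int_s^t\|\nabla v\|_{L^2}^2\dd\tau\lesssim 1+\|v(s)\|_{L^2}^2+\log\frac ts .
\end{equation}
Negative powers of the Stokes operator are also used in \cite{GM}, following \cite{KO}. There they serve to prove decay directly, and this requires $|\alpha|$ to be small.

We use a negative norm for a weaker purpose, namely boundedness. We estimate the momentum perturbation $m=\rho u-\alpha\Phi$ in the norm dual to $\|\nabla\varphi\|_{L^2}$, $\varphi\in V$. This norm sees neither the pressure nor the force on the obstacle, and it involves no derivative of $\rho$. Interpolating between it and the dissipation gives, up to harmless terms,
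\begin{equation}\label{i2}
\|v(t)\|_{L^2}^2\lesssim 1+\|\nabla v(t)\|_{L^2}\int_1^t\|v\|_{L^2}\|\nabla v\|_{L^2}\dd\tau .
\end{equation}
The right-hand side is sublinear in the energy, and this replaces the smallness used in \cite{LNSW}. Indeed, let $M$ be the supremum of $1+\|v\|_{L^2}^2$ on a finite time interval, and consider a window of length $L\le M$ in the variable $\log t$. By \eqref{i1}, the total dissipation in the window is $O(M)$. By \eqref{i2} and Hardy's inequality, the window contains a time at which the energy is $O(M^{3/2}/L)$. Restarting \eqref{i1} from that time gives
\[
M\lesssim M^{\frac32}L^{-1}+L ,
\]
and the choice $L=M^{3/4}$ bounds $M$. A higher-order Lyapunov functional then controls $t^{1/2}\|\nabla v\|_{L^2}$.

With these bounds we rescale the solution and pass to the limit, as Carpio \cite{Ca} did in the whole plane. The obstacle shrinks to a point and the density tends to one. We have no $L^1$ bound for the vorticity of the original flow, but we prove one for the limit flow. The uniqueness theorem of \cite{GW,GGL} then identifies the limit as $\alpha\Theta$. This gives convergence in the region $|x|\lesssim\sqrt t$, and the interpolation inequality extends it to all of $\Omega$. The rate \eqref{main3} follows from the same compactness argument applied to a normalized perturbation, together with the linear stability theorem of \cite{GW}.

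\subsection{Outline of the paper}

Section 2 contains the properties of $\Phi$ and shows that weak solutions are regular for positive times. Theorem \ref{T1} is proved in Section 3. In Section 4 we classify the large-scale limits and prove Theorems \ref{T2} and \ref{T3}. Appendix A states the tools taken from the literature, and Appendix B constructs weak solutions.

\section{Preliminaries}

\subsection{Notations}

We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl z=\partial_1z_2-\partial_2z_1$, $(a\otimes b)_{ij}=a_ib_j$ and $(\nabla z)_{ij}=\partial_jz_i$. Velocity fields are extended by $0$ and densities by $1$ outside $\Omega$, and integrals are taken over $\R^2$. The $L^p$ norm is $\|\cdot\|_p$, the $L^2$ norm is $\|\cdot\|$, and $(\cdot,\cdot)$ is the integral of the pointwise scalar product. For $z\in V$ we have
\begin{equation}\label{GN}
\|\curl z\|=\|\nabla z\|,\qquad \|z\|_p\le C_p\|z\|^{\frac2p}\|\nabla z\|^{1-\frac2p}\quad(2\le p<\infty).
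\end{equation}
The orthogonal projection onto $H$ is $\PP$, and $A$ is the Stokes operator.

\emph{From now on we shift time by one}, so that the data are prescribed at $t=1$. We fix a weak solution and set
\[
v(t):=u(t)-\alpha\Phi(t),\qquad \beta:=\frac1r\in\Big(0,\frac12\Big),\qquad \dot z:=\partial_tz+u\cdot\nabla z .
\]
By \eqref{GN}, $u\in L^4(1,T;L^4)$ for all $T$. Constants $C,c>0$ may depend on $\Omega$, $\chi$, the data and $\|v\|_{L^\infty(1,2;H)}$. They never depend on time or on the index of a sequence.

\subsection{Properties of the truncated vortex}

\begin{lem}\label{L21}
For $t\ge s\ge1$, the following statements hold.

{\rm(i)} With $\ell=(t+|x|^2)^{1/2}$,
\begin{equation}\label{Phi1}
|\Phi|\le C\ell^{-1},\qquad|\nabla\Phi|\le C\ell^{-2},\qquad|\partial_t\Phi|\le C\ell^{-3}.
\end{equation}
The field $\Theta$ satisfies the same bounds for all $t>0$. Moreover,
\begin{equation}\label{rho1}
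\|(\rho(t)-1)\ell^{-j}\|\le Ct^{\frac{1-j}2-\beta},\qquad j=1,2,3 .
\end{equation}

{\rm(ii)} The field $\Phi\cdot\nabla\Phi$ is a gradient, $\Phi(t)-\Phi(s)\in V$, and
\begin{equation}\label{Phi2}
\|\Phi(t)-\Phi(s)\|^2\le\frac1{4\pi}\log\frac ts .
\end{equation}

{\rm(iii)} There is a smooth function $k$, supported in $\overline{B}_{2R_0}$, such that
\begin{equation}\label{Phi3}
\alpha(\partial_t\Phi-\Delta\Phi)=\nabla^\perp k,\qquad \|k\|_{H^1}+t\|\partial_tk\|\le Ct^{-1}.
\end{equation}
\end{lem}

\begin{proof}
From \eqref{Oseen} we have $|\Theta|\le C|x|\ell^{-2}$, $|\nabla\Theta|\le C\ell^{-2}$ and $\partial_t\Theta=\Delta\Theta=\nabla^\perp G$. This gives \eqref{Phi1}. H\"older's inequality with $\frac1p=\frac12-\beta$ and $\|\ell^{-j}\|_p=Ct^{1/p-j/2}$ gives \eqref{rho1}.

The field $\Phi\cdot\nabla\Phi=-|\Phi|^2x/|x|^2$ is radial, hence a gradient. The difference $\Phi(t)-\Phi(s)$ is a Schwartz field, and its radial truncations lie in $C^\infty_{c,\sigma}(\Omega)$. Frullani's formula yields
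\[
\|\Phi(t)-\Phi(s)\|^2\le\frac1{2\pi}\int_0^\infty\big(e^{-\frac{y^2}{4t}}-e^{-\frac{y^2}{4s}}\big)\frac{{\rm d}y}y=\frac1{4\pi}\log\frac ts .
\]

Finally, regard $\chi$ and $G$ as functions of the radius $y$, and put $\widetilde G=-\int_{|x|}^\infty\chi\,\partial_yG\dd y$. Then $\partial_t\Phi=\nabla^\perp\widetilde G$ and $\Delta\Phi=\nabla^\perp\curl\Phi$. The function $k=\alpha(\widetilde G-\curl\Phi)$ vanishes outside $B_{2R_0}$. Inside this disk, the explicit formulas give $|k|+|\nabla k|\le Ct^{-1}$ and $|\partial_tk|\le Ct^{-2}$.
\end{proof}

Since $\|(1-\chi)\Theta(t)\|_{H^1}\le Ct^{-1}$ and $\partial_t\Theta=\nabla^\perp G$, we have
\begin{equation}\label{shift}
\mathcal X(t-1)\le\|v(t)\|+t^{\frac12}\|\nabla v(t)\|+Ct^{-\frac12},\qquad t\ge2 .
\end{equation}
It therefore suffices to estimate $v$.

\subsection{Regularity of weak solutions}

Let $I$ be a compact time interval and $z_1,z_2\in H^1(I;H)\cap L^2(I;V)$. Then $(\rho z_1,z_2)$ is absolutely continuous and
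\begin{equation}\label{prod}
\frac{\rm d}{{\rm d}t}(\rho z_1,z_2)=(\rho\dot z_1,z_2)+(\rho z_1,\dot z_2).
\end{equation}
For smooth fields compactly supported in $\Omega$, this is the continuity equation tested with $z_1\cdot z_2$. The general case follows by density, because the space above embeds in $C(I;H)\cap L^4(I;L^4)$. We also introduce
\begin{equation}\label{R}
R:=(\rho-1)(\alpha\partial_t\Phi+\alpha^2\Phi\cdot\nabla\Phi),\qquad \|R(t)\|\le Ct^{-1-\beta},
\end{equation}
where the bound comes from Lemma \ref{L21}(i). Results related to the next proposition, for finite-energy flows in the plane, can be found in \cite{CDSV}.

\begin{prop}\label{P22}
We have $v\in H^1_{\rm loc}((1,\infty);H)\cap L^2_{\rm loc}((1,\infty);D(A))\subset C((1,\infty);V)$, and for almost every $t$,
\begin{equation}\label{veq}
\PP\big(\rho\dot v+\alpha\rho\,v\cdot\nabla\Phi+R+\nabla^\perp k\big)+Av=0 .
\end{equation}
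Equivalently, $(\rho\dot u,\varphi)+(\nabla u,\nabla\varphi)=0$ for all $\varphi\in V$.
\end{prop}

\begin{proof}
Fix $T>1$ and put $g=-\alpha\rho\,v\cdot\nabla\Phi-R-\nabla^\perp k\in L^2(1,T;L^2)$. Test the continuity equation with $\alpha\Phi\cdot\varphi$ and subtract the result from \eqref{weak}. By Lemma \ref{L21} and density, $z=v$ solves the linear problem
\begin{equation}\label{lin}
\frac{\rm d}{{\rm d}t}(\rho z,\varphi)=(\rho z\otimes u-\nabla z,\nabla\varphi)+(g,\varphi),\qquad\varphi\in V .
\end{equation}
In particular, $\rho v$ agrees, outside a null set of times, with an absolutely continuous $V'$-valued function. Choose $s\in(1,T)$ outside this set with $v(s)\in V$.

\emph{Step 1: a regular solution of \eqref{lin}.} Let $I$ be an interval of length at most one, and let $\tilde g\in L^2(I;L^2)$. Consider $\PP(\rho\partial_tz)+Az=\PP\tilde g$ with initial value $z_0\in V$. Testing with $\partial_tz$ gives
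\[
\rho_*\|\partial_tz\|^2+\frac{\rm d}{{\rm d}t}\|\nabla z\|^2\le\rho_*^{-1}\|\tilde g\|^2 .
\]
Galerkin's method and the equation thus give a unique solution in $X=H^1(I;H)\cap L^2(I;D(A))\cap C(I;V)$, with $\|z\|_X\le C(\|z_0\|_{H^1}+\|\tilde g\|_{L^2(I;L^2)})$. Since $D(A)\subset H^2(\Omega)$,
\[
\|\rho\,u\cdot\nabla z\|_{L^2(I;L^2)}\le C\|u\|_{L^4(I;L^4)}\|z\|_X .
\]
Divide $[s,T]$ into finitely many intervals on which $\|u\|_{L^4(I;L^4)}$ is small. The contraction principle gives a solution $\tilde v$ of class $X$ on $[s,T]$ of
\[
\PP\big(\rho(\partial_t\tilde v+u\cdot\nabla\tilde v)\big)+A\tilde v=\PP g,\qquad \tilde v(s)=v(s).
\]
By \eqref{prod}, $\tilde v$ satisfies \eqref{lin}.

\emph{Step 2: uniqueness for \eqref{lin}.} Let $z=v-\tilde v$ on $[s,T]$ and $z=0$ on $(1,s)$. Then $z\in L^\infty(1,T;H)\cap L^2(1,T;V)$ solves \eqref{lin} with $g=0$. Put $e=(\rho z,z)$ and $B=\rho z\otimes u-\nabla z\in L^2(1,T;L^2)$. Write $f^h(t)=f(t+h)$ and $f_h(t)=h^{-1}\int_t^{t+h}f\dd\tau$. For almost every $t$,
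\begin{align*}
\frac{e^h-e}h&=\frac1h(\rho^hz^h-\rho z,z^h+z)-\frac1h(\rho^h-\rho,z^h\cdot z)\\
&=\big(B_h,\nabla(z^h+z)\big)-\big((\rho u)_h,\nabla(z^h\cdot z)\big).
\end{align*}
The function $z^h(t)\cdot z(t)$ is admissible in the continuity equation, since it is an $L^1$ limit of test functions whose gradients converge in $L^{4/3}$. In space-time, $\rho u,z\in L^4$ and $B,\nabla z\in L^2$. Hence, as $h\to0$, the right-hand side converges in $L^1_{\rm loc}(1,T)$ to
\[
2(B,\nabla z)-(\rho u,\nabla|z|^2)=-2\|\nabla z\|^2 .
\]
So $e'\le0$ in distributions. As $e=0$ on $(1,s)$, we get $z=0$. Since $s$ can be taken arbitrarily close to $1$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We use the functionals
\begin{gather*}
\E(t):=\int\rho|v|^2\dd x,\qquad \Q(t):=\int\frac{|v|^2}{t+|x|^2}\dd x,\\
Y(t):=1+\|v(t)\|^2,\qquad \mathcal D(t):=\|\nabla v(t)\|+t^{-\frac12}.
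\end{gather*}
Note that $\E$ is comparable to $\|v\|^2$ and that $\Q\le t^{-1}\|v\|^2$. The main step is the following \emph{a priori} estimate, which is proved in Subsections 3.1--3.3.

\begin{prop}\label{P31}
We have
\begin{equation}\label{unif}
\sup_{t>1}Y(t)+\sup_{t\ge2}\int_{t/2}^t\mathcal D^2\dd\tau+\sup_{t>1}\,t^{-\frac12}\int_1^t\mathcal D\dd\tau\le C .
\end{equation}
\end{prop}

\subsection{Energy estimates}

The first lemma adapts the logarithmic estimate of Gallay and Maekawa \cite{GM} to variable density.

\begin{lem}\label{L32}
For $1<s\le t$,
\begin{equation}\label{log}
Y(t)+\int_s^t\mathcal D^2\dd\tau\le C\Big(Y(s)+\log\frac ts\Big).
\end{equation}
\end{lem}

\begin{proof}
Fix $t$, and put $b=\alpha\Phi(t)$ and $z(\tau)=u(\tau)-b$ for $s\le\tau\le t$. Then $z(\tau)\in V$ and $\dot u=\dot z+(z+b)\cdot\nabla b$. Proposition \ref{P22} and \eqref{prod} give
\[
\frac12\frac{\rm d}{{\rm d}\tau}(\rho z,z)+(\nabla u,\nabla z)=-\big(\rho(z+b)\cdot\nabla b,z\big).
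\]
We have $2(\nabla u,\nabla z)\ge\|\nabla u\|^2-\|\nabla b\|^2$. By \eqref{Phi1}, $\|\nabla b\|_\infty+\|\nabla b\|^2+\|b\cdot\nabla b\|\le Ct^{-1}$. Therefore
\[
\frac{\rm d}{{\rm d}\tau}(\rho z,z)+\|\nabla u\|^2\le\frac Ct\big(1+(\rho z,z)\big).
\]
The interval has length less than $t$, so Gronwall's inequality yields
\[
\|z(t)\|^2+\int_s^t\|\nabla u\|^2\dd\tau\le C(1+\|z(s)\|^2).
\]
Now $z(t)=v(t)$, and $\|z(s)\|^2\le2\|v(s)\|^2+C\log(t/s)$ by \eqref{Phi2}. Since $\mathcal D(\tau)^2\le C\|\nabla u(\tau)\|^2+C\tau^{-1}$, we obtain \eqref{log}.
\end{proof}

\begin{lem}\label{L33}
For almost every $t>1$,
\begin{equation}\label{en1}
\E'+\|\nabla v\|^2\le C\Q+Ct^{-1-\beta}\big(\|v\|+t^{-\beta}\big).
\end{equation}
Consequently, if $s>1$ and $t/2\le s\le t$, then
\begin{equation}\label{en2}
\E(t)+\int_s^t\|\nabla v\|^2\dd\tau\le C\big(\E(s)+t^{-2\beta}\big).
\end{equation}
\end{lem}

\begin{proof}
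Testing \eqref{veq} with $v$ gives
\[
\tfrac12\E'+\|\nabla v\|^2=-\alpha(\rho\,v\cdot\nabla\Phi,v)-(R,v)+(k,\curl v).
\]
By \eqref{Phi1}, \eqref{R} and \eqref{Phi3}, the three terms on the right are bounded by $C\Q$, $Ct^{-1-\beta}\|v\|$ and $\frac12\|\nabla v\|^2+Ct^{-2}$, respectively. This proves \eqref{en1}. Its right-hand side is at most $Ct^{-1}(\E+t^{-2\beta})$, and \eqref{en2} follows from Gronwall's inequality.
\end{proof}

\subsection{Evolution of the negative norm}

For $f\in L^2$, set
\[
\|f\|_{-1}:=\sup\{|(f,\varphi)|:\varphi\in V,\ \|\nabla\varphi\|\le1\}\in[0,\infty].
\]
The momentum perturbation and its initial value are
\[
m:=\rho u-\alpha\Phi=\rho v+\alpha(\rho-1)\Phi,\qquad m_0:=\rho_0v_0+\alpha(\rho_0-1)\Phi(1).
\]
By \eqref{rho1}, both belong to $L^2$, and
\begin{equation}\label{mv}
\|m(t)-(\rho v)(t)\|\le Ct^{-\beta}.
\end{equation}
The norm $\|m_0\|_{-1}$ may be infinite. We measure the low frequencies of $m_0$ by
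\[
\eta(t):=\sup\{|(m_0,\varphi)|:\varphi\in V,\ \|\varphi\|^2+t\|\nabla\varphi\|^2\le1\}\le\|m_0\| .
\]
A bounded sequence in $L^2(\R^2)$ whose gradients tend to zero converges weakly to zero. Hence
\begin{equation}\label{eta}
\lim_{t\to\infty}\eta(t)=0 .
\end{equation}

\begin{lem}\label{L34}
For $t>1$ and $\varphi\in V$,
\begin{equation}\label{meq}
(m(t),\varphi)=(m_0,\varphi)+\int_1^t(F-\nabla v,\nabla\varphi)\dd\tau,
\end{equation}
where $F=\rho(v\otimes v+\alpha\Phi\otimes v+\alpha v\otimes\Phi)+F_0$, and
\begin{equation}\label{F}
\|F_0\|\le Ct^{-\frac12-\beta},\qquad \|F\|\le C\big(\|v\|\|\nabla v\|+\Q^{\frac12}+t^{-\frac12-\beta}\big).
\end{equation}
Moreover,
\begin{gather}
\|m(t)-m_0\|_{-1}\le C\int_1^tY^{\frac12}\mathcal D\dd\tau,\label{neg}\\
\E(t)\le C\big(\eta(t)^2+t^{-2\beta}\big)+C\|\nabla v(t)\|\Big(t^{\frac12}+\int_1^tY^{\frac12}\mathcal D\dd\tau\Big).\label{interp}
\end{gather}
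\end{lem}

\begin{proof}
By Lemma \ref{L21}, $(\Phi\otimes\Phi,\nabla\varphi)=0$ and $\alpha(\Delta\Phi-\partial_t\Phi,\varphi)=(k,\curl\varphi)$. So \eqref{weak} gives \eqref{meq}, with the matrix field $F_0$ defined by
\[
F_0:\nabla\varphi=\alpha^2(\rho-1)\Phi\otimes\Phi:\nabla\varphi+k\curl\varphi .
\]
The identity extends to all $\varphi\in V$ by density and to all $t>1$ by continuity. The bounds \eqref{F} follow from \eqref{GN} and Lemma \ref{L21}. They imply $\|F\|+\|\nabla v\|\le CY^{1/2}\mathcal D$, which gives \eqref{neg}. Finally,
\begin{align*}
\E&=(\rho v-m,v)+(m_0,v)+(m-m_0,v)\\
&\le Ct^{-\beta}\|v\|+\eta(t)\big(\|v\|+t^{\frac12}\|\nabla v\|\big)+\|m-m_0\|_{-1}\|\nabla v\| .
\end{align*}
Young's inequality, \eqref{neg} and $\eta\le C$ yield \eqref{interp}.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Proposition \ref{P31}]
Fix $T>2$ and let $M=\sup_{1<t\le T}Y(t)$, so that $1\le M<\infty$. By \eqref{log}, the integral of $\mathcal D^2$ over $(\max\{1,t/2\},t)$ is at most $CM$ for every $t\le T$. The Cauchy-Schwarz inequality on dyadic intervals then gives
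\begin{equation}\label{dy}
\int_1^s\mathcal D\dd\tau\le C(Ms)^{\frac12},\qquad 1<s\le T .
\end{equation}
Set $L=M^{3/4}\in[1,M]$. We claim that
\begin{equation}\label{claim}
Y(t)\le CL,\qquad 1<t\le T,
\end{equation}
with $C$ independent of $T$. For $t\le2e^L$, this follows from \eqref{log} and the boundedness of $Y$ on $(1,2]$.

Let $t>2e^L$ and $s=te^{-L}$. By \eqref{log},
\begin{equation}\label{win}
\|\mathcal D\|_{L^2(s,t)}^2\le C(M+L)\le CM .
\end{equation}
Put $\overline{\mathcal D}(\tau)=\tau^{-1}\int_1^\tau\mathcal D$, and split this integral at $s$. Hardy's inequality, \eqref{dy} and \eqref{win} give
\[
\|\overline{\mathcal D}\|_{L^2(s,t)}\le s^{-\frac12}\int_1^s\mathcal D\dd\tau+2\|\mathcal D\|_{L^2(s,t)}\le CM^{\frac12}.
\]
Since $\tau^{-1/2}\le\mathcal D(\tau)$, the interpolation inequality \eqref{interp} implies
\[
\frac{Y(\tau)}\tau\le\frac C\tau+C\mathcal D(\tau)^2+CM^{\frac12}\mathcal D(\tau)\overline{\mathcal D}(\tau).
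\]
Integrating over $(s,t)$, we find
\[
\int_s^tY(\tau)\frac{{\rm d}\tau}\tau\le C\big(L+M+M^{\frac32}\big)\le CM^{\frac32}.
\]
The interval $(s,t)$ has measure $L$ with respect to ${\rm d}\tau/\tau$. Hence it contains a time $\tau_*$ with $Y(\tau_*)\le CM^{3/2}/L=CL$. Applying \eqref{log} on $[\tau_*,t]$ proves \eqref{claim}.

Taking the supremum in \eqref{claim} gives $M\le CM^{3/4}$. So $M$ is bounded independently of $T$, and the other two bounds in \eqref{unif} follow from \eqref{log} and \eqref{dy}.
\end{proof}

\subsection{A higher-order Lyapunov functional}

The truncation error $\nabla^\perp k$ is only $O(t^{-1})$ in $L^2$. This is too large for a source term in the $H^1$ estimate, so we include $k$ in the functional.

\begin{prop}\label{P35}
For $t\ge2$,
\begin{equation}\label{grad}
t^{\frac12}\|\nabla v(t)\|\le C\Big(\sup_{t/2<\tau\le t}\|v(\tau)\|+t^{-\beta}\Big).
\end{equation}
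\end{prop}

\begin{proof}
Define
\[
\E_1:=\|\curl v-k\|^2+t^{-2}=\|\nabla v\|^2+2(\nabla^\perp k,v)+\|k\|^2+t^{-2}.
\]
By \eqref{Phi3}, $\E_1$ is comparable to $\|\nabla v\|^2+t^{-2}$. Write \eqref{veq} as
\[
\PP(\rho\partial_tv+f+\nabla^\perp k)+Av=0,\qquad f:=\rho\,u\cdot\nabla v+\alpha\rho\,v\cdot\nabla\Phi+R .
\]
Then
\begin{align}
\E_1'&=2(Av+\nabla^\perp k,\partial_tv)-2(\partial_tk,\curl v-k)-2t^{-3}\nonumber\\
&\le-\rho_*\|\partial_tv\|^2+C\|f\|^2+Ct^{-1}\E_1 .\label{E1}
\end{align}
Lemma \ref{LA1}, the bound $\|v\|\le C$ and the equation give
\[
\|v\|_\infty^2\le C\|Av\|\le C\big(\|\partial_tv\|+\|f\|+t^{-1}\big).
\]
On the other hand, \eqref{Phi1} and \eqref{R} give
\[
\|f\|^2\le C\big(\|v\|_\infty^2+t^{-1}\big)\|\nabla v\|^2+Ct^{-2}\big(\|v\|^2+t^{-2\beta}\big).
\]
We combine these two bounds and absorb $\|f\|$ by Young's inequality:
\[
\|f\|^2\le C\|\partial_tv\|\|\nabla v\|^2+C\mathcal D^2\|\nabla v\|^2+Ct^{-2}\big(\|v\|^2+t^{-2\beta}\big).
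\]
Inserting this in \eqref{E1} and absorbing $\|\partial_tv\|$, we obtain
\[
\E_1'\le C\mathcal D^2\E_1+Ct^{-2}\big(\|v\|^2+t^{-2\beta}\big).
\]
Let $a$ denote the expression in parentheses in \eqref{grad}. By \eqref{unif} and Gronwall's inequality, $\E_1(t)\le C\E_1(s)+Ca^2/t$ for $t/2<s\le t$. By \eqref{en2}, $\int_{t/2}^t\E_1\dd s\le Ca^2$. Integration in $s$ proves \eqref{grad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A weak solution is constructed in Appendix B. The continuity is part of Proposition \ref{P22}. The bound \eqref{main1} follows from Propositions \ref{P31} and \ref{P35}, together with \eqref{shift}.
\end{proof}

\section{Justification of the Oseen asymptotics}

\subsection{Rigidity of the limit flow}

Let $H^1_\sigma$ be the space of divergence-free fields in $H^1(\R^2)$. In this subsection, $\PP$ is the Leray projection on $\R^2$. The next proposition covers both the nonlinear and the linearized equation for a perturbation of $\alpha\Theta$.

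\begin{prop}\label{P41}
Suppose that either $\kappa=1$ and $\mu=0$, or $\kappa=0$ and $0\le\mu<\frac12$. Let $w:(0,1]\to H^1_\sigma$ be a weakly continuous solution, in the sense of distributions, of
\begin{equation}\label{weq}
\partial_tw-\Delta w+\PP\dv S=0,\qquad S:=\kappa\,w\otimes w+\alpha(\Theta\otimes w+w\otimes\Theta).
\end{equation}
Assume that, for $0<t\le1$ and $\varphi\in H^1_\sigma$,
\begin{equation}\label{wb}
\|w(t)\|+t^{\frac12}\|\nabla w(t)\|\le Ct^{-\mu},\qquad |(w(t),\varphi)|\le Ct^{\frac12-\mu}\|\nabla\varphi\| .
\end{equation}
Then $w=0$.
\end{prop}

\begin{proof}
Away from $t=0$, the field $\Theta$ is bounded with all its derivatives. The usual parabolic smoothing in two dimensions therefore gives $w\in C((0,1];H^j)$ for every $j$.

By \eqref{wb}, $\|S(\tau)\|\le C\tau^{-1/2-\mu}$ and $\|e^{(t-s)\Delta}w(s)\|\le C(t-s)^{-1/2}s^{1/2-\mu}$. We may thus let $s\to0$ in Duhamel's formula on $[s,t]$:
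\begin{equation}\label{Du1}
w(t)=-\int_0^tK(t-\tau)*S(\tau)\dd\tau .
\end{equation}
Here $K(h)$ is the kernel of $e^{h\Delta}\PP\dv$. It satisfies $|K(h,x)|\le C(h^{1/2}+|x|)^{-3}$ (see \cite[Chapter 11]{LR}), so that
\begin{equation}\label{K}
\|K(h)\|_1\le Ch^{-\frac12},\qquad\|K(h)\|_{4/3}\le Ch^{-\frac34},\qquad\||x|K(h)\|_{4/3}\le Ch^{-\frac14}.
\end{equation}
The vorticity $\xi=\curl w$ solves $\partial_t\xi-\Delta\xi+\dv J=0$, where
\[
J:=\kappa\,w\xi+\alpha\,wG+\alpha\,\Theta\xi,\qquad \dv J=\curl\dv S .
\]
Taking the curl of \eqref{Du1}, we get
\begin{equation}\label{Du2}
\xi(t)=-\int_0^{t/2}\curl\dv e^{(t-\tau)\Delta}S(\tau)\dd\tau-\int_{t/2}^t\dv e^{(t-\tau)\Delta}J(\tau)\dd\tau .
\end{equation}
We shall use $\|\Theta(\tau)\|_4\le C\tau^{-1/4}$ repeatedly.

\emph{Case 1: $\kappa=1$ and $\mu=0$.} We have $\|w\otimes w\|_1\le C$ and $\|\Theta\otimes w\|_{4/3}\le C\tau^{-1/4}$. By \eqref{Du1} and \eqref{K},
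\[
\|w(t)\|_{4/3}\le C\int_0^t\big((t-\tau)^{-\frac34}+(t-\tau)^{-\frac12}\tau^{-\frac14}\big)\dd\tau\le Ct^{\frac14}.
\]
It follows that $\|S(\tau)\|_1\le C$. Next, $\|w\xi+\alpha wG\|_1\le C\tau^{-1/2}$ and $\|\Theta\xi\|_{4/3}\le C\tau^{-3/4}$. By \eqref{Du2},
\[
\|\xi(t)\|_{4/3}\le C\int_0^{t/2}t^{-\frac54}\dd\tau+C\int_{t/2}^t\big((t-\tau)^{-\frac34}\tau^{-\frac12}+(t-\tau)^{-\frac12}\tau^{-\frac34}\big)\dd\tau\le Ct^{-\frac14}.
\]
Hence $\|J(\tau)\|_1\le C\tau^{-1/2}$. A second use of \eqref{Du2} gives
\[
\|\xi(t)\|_1\le C\int_0^{t/2}t^{-1}\dd\tau+C\int_{t/2}^t(t-\tau)^{-\frac12}\tau^{-\frac12}\dd\tau\le C .
\]
Duhamel's formula from a positive time shows that $\xi\in C((0,1];L^1)$. By \eqref{wb}, $\xi(t)\to0$ in distributions as $t\to0$. In view of the $L^1$ bound, this convergence also holds weakly$^*$ in the space of finite measures.

Since $\xi\in L^{4/3}$ and $w\in L^4$, the field $w$ is the Biot-Savart velocity of $\xi$. Thus $\omega=\alpha G+\xi\in C((0,1];L^1\cap L^\infty)$ solves the vorticity equation, is bounded in $L^1$, and tends to $\alpha\delta_0$ as $t\to0$. Lemma \ref{LA3} gives $\xi=0$, and so $w=0$.

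\emph{Case 2: $\kappa=0$.} Now $\|S\|_{4/3}\le C\tau^{-1/4-\mu}$ and $\||x|S\|\le C\tau^{-\mu}$. We use $|x|\le|x-y|+|y|$ in the convolution \eqref{Du1}. Young's inequality and \eqref{K} give
\[
\||x|w(t)\|\le C\int_0^t\big((t-\tau)^{-\frac14}\tau^{-\frac14-\mu}+(t-\tau)^{-\frac12}\tau^{-\mu}\big)\dd\tau\le Ct^{\frac12-\mu}.
\]
Let $\varpi_t=(1+|x|^2/t)^{1/2}$. For $\tau\le t$, it follows that
\[
\|\varpi_t^2S(\tau)\|\le C\tau^{-\frac12}\|w(\tau)\|+Ct^{-1}\||x|w(\tau)\|\le C\tau^{-\frac12-\mu}.
\]
For $0<h\le t$ and $0\le i,j\le2$, the inequality $\varpi_t(x)\le2\varpi_t(x-y)\varpi_t(y)$ gives
\[
\|\varpi_t^j\nabla^ie^{h\Delta}f\|\le Ch^{-\frac i2}\|\varpi_t^jf\| .
\]
We claim that
\begin{equation}\label{wt}
\|\varpi_t^j\xi(t)\|\le Ct^{-\frac12-\mu},\qquad j=0,1,2 .
\end{equation}
For $j=0$ this is contained in \eqref{wb}. Suppose that it holds for $j-1$. For $t/2\le\tau\le t$ we have $|\Theta(\tau)|\le Ct^{-1/2}\varpi_t^{-1}$ and $\varpi_t^2G(\tau)\le Ct^{-1}$, so $\|\varpi_t^jJ(\tau)\|\le Ct^{-1-\mu}$. Then \eqref{Du2} gives
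\[
\|\varpi_t^j\xi(t)\|\le Ct^{-1}\int_0^{t/2}\tau^{-\frac12-\mu}\dd\tau+Ct^{-1-\mu}\int_{t/2}^t(t-\tau)^{-\frac12}\dd\tau\le Ct^{-\frac12-\mu},
\]
which proves \eqref{wt}.

In particular $\xi(t)\in L^1\cap L^2$, and $w$ is again its Biot-Savart velocity. Also $\int\xi\dd x=0$, because $\widehat\xi$ is continuous and $|\widehat\xi(\zeta)|/|\zeta|\in L^2$. Choose $\nu\in(\mu,\frac12)$. Lemma \ref{LA4} and \eqref{wt} yield
\[
t^{\frac12}\|\varpi_t^2\xi(t)\|\le C\Big(\frac st\Big)^\nu s^{-\mu},\qquad0<s<t .
\]
Letting $s\to0$, we obtain $\xi=0$ and $w=0$.
\end{proof}

\subsection{The large-scale limit}

\begin{prop}\label{P42}
Let $0\le\mu<\frac12$, $T_n\to\infty$ and $\kappa_n>0$. Suppose that either $\kappa_n\equiv1$ and $\mu=0$, or $\kappa_n\to0$. Assume that
\begin{gather}
\|v(t)\|+t^{-\beta}\le C\kappa_n\Big(\frac{T_n}t\Big)^\mu,\qquad 1<t\le T_n,\label{H1}\\
\eta(T_n)+T_n^{-\beta}=o(\kappa_n).\label{H2}
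\end{gather}
Then, for $2\le t\le T_n$,
\begin{equation}\label{Fn}
\|\nabla v(t)\|+\|F(t)\|\le C\kappa_nT_n^\mu t^{-\frac12-\mu},\qquad\int_1^t\big(\|\nabla v\|+\|F\|\big)\dd\tau\le C\kappa_nT_n^\mu t^{\frac12-\mu}.
\end{equation}
Moreover, for every $\delta\in(0,1)$,
\begin{equation}\label{Q0}
\int_{\delta T_n}^{T_n}\Q(t)\dd t=o(\kappa_n^2).
\end{equation}
\end{prop}

\begin{proof}
The first bound in \eqref{Fn} follows from \eqref{grad}, \eqref{F}, \eqref{H1} and $\|v\|\le C$. For the second, the integral over $(1,2)$ is bounded by a constant, and $\kappa_nT_n^\mu\ge c$ by \eqref{H1}.

To prove \eqref{Q0}, it is enough to show that every subsequence has a further subsequence along which it holds. Let $\kappa=\lim\kappa_n\in\{0,1\}$ and $\lambda_n=T_n^{1/2}$. Define
\begin{gather*}
(w_n,m_n)(t,x)=\frac{\lambda_n}{\kappa_n}(v,m)(T_nt,\lambda_nx),\qquad F_n(t,x)=\frac{T_n}{\kappa_n}F(T_nt,\lambda_nx),\\
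\rho_n(t,x)=\rho(T_nt,\lambda_nx),\qquad\chi_n(x)=\chi(\lambda_nx).
\end{gather*}
By \eqref{H1} and \eqref{Fn}, for $2/T_n\le t\le1$,
\begin{equation}\label{wn}
\|w_n(t)\|+t^{\frac12}\big(\|\nabla w_n(t)\|+\|F_n(t)\|\big)\le Ct^{-\mu}.
\end{equation}
We have $\|\rho_n(t)-1\|_r\le CT_n^{-\beta}$, and
\begin{gather*}
m_n-w_n=(\rho_n-1)\big(w_n+\alpha\kappa_n^{-1}\chi_n\Theta\big),\\
F_n=\rho_n\big(\kappa_nw_n\otimes w_n+\alpha\chi_n(\Theta\otimes w_n+w_n\otimes\Theta)\big)+F_{0,n},
\end{gather*}
where $\|F_{0,n}(t)\|\le C\kappa_n^{-1}T_n^{-\beta}t^{-1/2-\beta}$. By H\"older's inequality, \eqref{GN} and \eqref{H2}, both $m_n-w_n$ and $F_{0,n}$ tend to zero in $L^2$, locally uniformly in $t\in(0,1]$.

Let $\varphi\in C^\infty_{c,\sigma}(\R^2\setminus\{0\})$. For large $n$, the field $\lambda_n^{-1}\varphi(\cdot/\lambda_n)$ belongs to $V$. So \eqref{meq} gives
\begin{equation}\label{mn}
(m_n(t),\varphi)-(m_n(s),\varphi)=\int_s^t(F_n-\nabla w_n,\nabla\varphi)\dd\tau .
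\end{equation}
By \eqref{meq}, \eqref{Fn} and the definition of $\eta$, we also have
\begin{equation}\label{mn0}
|(m_n(t),\varphi)|\le\kappa_n^{-1}\eta(T_n)\|\varphi\|_{H^1}+Ct^{\frac12-\mu}\|\nabla\varphi\|,\qquad 2/T_n\le t\le1 .
\end{equation}
The functions $(m_n(\cdot),\varphi)$ are thus uniformly bounded and uniformly Lipschitz on compact subsets of $(0,1]$. By Lemma \ref{LA2}, a countable family of such $\varphi$ is dense in $H^1_\sigma$. The Arzel\`a-Ascoli theorem, a diagonal argument and \eqref{wn} give a subsequence and a weakly continuous $w:(0,1]\to H^1_\sigma$ such that
\[
w_n(t)\rightharpoonup w(t)\quad\text{in }H^1,\qquad\text{for every }t\in(0,1].
\]
By Rellich's theorem, the convergence is strong in $L^4_{\rm loc}(\R^2)$.

The $\rho_n$ are uniformly bounded and tend to $1$ in measure. So we can pass to the limit in \eqref{mn} by dominated convergence in time, and in \eqref{mn0} by \eqref{H2}. This gives the weak form of \eqref{weq} and the bounds \eqref{wb} for test fields supported away from the origin. Since $S$ and $\nabla w$ are locally bounded in time with values in $L^2$, Lemma \ref{LA2} extends them to all $\varphi\in H^1_\sigma$. Proposition \ref{P41} now yields $w=0$.

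Finally, for every $a>0$,
\[
\kappa_n^{-2}\int_{\delta T_n}^{T_n}\Q\dd t=\int_\delta^1\!\!\int\frac{|w_n|^2}{t+|x|^2}\dd x\dd t\le\frac1\delta\int_\delta^1\!\!\int_{B_a}|w_n|^2\dd x\dd t+\frac C{a^2}.
\]
Letting $n\to\infty$ and then $a\to\infty$ proves \eqref{Q0}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By Proposition \ref{P31} and \eqref{eta}, Proposition \ref{P42} applies to any sequence $T_n\to\infty$, with $\kappa_n=1$ and $\mu=0$. Hence
\begin{equation}\label{Q1}
\lim_{t\to\infty}\int_{t/2}^t\Q\dd\tau=0 .
\end{equation}
It remains to control the energy in the region $|x|\gg t^{1/2}$. By \eqref{interp} and \eqref{unif},
\[
\E^2\le C\big(\eta^4+t^{-4\beta}\big)+Ct\|\nabla v\|^2 .
\]
Inserting this in \eqref{en1}, we obtain the Lyapunov inequality
\[
\E'+\frac ct\E^2\le\mathcal R(t):=C\big(\Q+t^{-1-\beta}+t^{-1}\eta^4\big).
\]
By \eqref{Q1} and \eqref{eta}, $\int_{t/2}^t\mathcal R\dd\tau\to0$ as $t\to\infty$. Let $\eps>0$. Since $\E^2\ge2\eps\E-\eps^2$, integration gives
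\[
\E(t)\le\Big(\frac2t\Big)^{2c\eps}\E(2)+\frac\eps2+\int_2^t\Big(\frac\tau t\Big)^{2c\eps}\mathcal R(\tau)\dd\tau .
\]
The last term tends to zero, as one sees by splitting the integral dyadically. Thus $\limsup_{t\to\infty}\E(t)\le\eps/2$ for every $\eps>0$, that is, $\|v(t)\|\to0$. Now \eqref{main2} follows from \eqref{grad} and \eqref{shift}. \hfill$\Box$

\subsection{Proof of Theorem \ref{T3}}

In Lemma \ref{L34} the viscous term was treated as a source. To reach every $\mu<\frac12$, we need a version of the negative norm estimate that uses its sign.

\begin{lem}\label{L43}
For $T\ge2$,
\begin{equation}\label{avg}
\frac1T\int_1^T\E\dd t\le C\big(\eta(T)^2+T^{-2\beta}\big)+\frac CT\Big(\int_1^T\|F\|\dd t\Big)^2 .
\end{equation}
\end{lem}

\begin{proof}
Equip $V$ with the scalar product $[\varphi,\psi]=(\nabla\varphi,\nabla\psi)+T^{-1}(\varphi,\psi)$. Define $\phi(t)\in V$ by
\[
[\phi(t),\psi]=(m(t),\psi)\quad\text{for all }\psi\in V,
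\]
and let $N=[\phi,\phi]^{1/2}$. By \eqref{meq}, $\phi\in H^1(1,T;V)$ and $N(1)=T^{1/2}\eta(T)$. Moreover,
\[
\tfrac12(N^2)'=(F,\nabla\phi)-(\nabla v,\nabla\phi)=(F,\nabla\phi)-(m,v)+T^{-1}(v,\phi).
\]
By \eqref{mv}, $(m,v)\ge\frac34\E-Ct^{-2\beta}$. Also
\[
T^{-1}|(v,\phi)|\le T^{-\frac12}N\|v\|\le\tfrac14\E+CT^{-1}N^2 .
\]
Therefore $(N^2)'+\E\le2\|F\|N+CT^{-1}N^2+Ct^{-2\beta}$, and Gronwall's inequality gives
\[
\sup_{[1,T]}N^2+\int_1^T\E\dd t\le CT\big(\eta(T)^2+T^{-2\beta}\big)+C\sup_{[1,T]}N\int_1^T\|F\|\dd t .
\]
Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $\mu<\beta$, the exponent $p$ defined by $\frac1p=\frac1q-\frac1r$ lies in $(2,\infty)$. Hence $\Phi(1)\in L^p$ and $m_0\in L^q$. By \eqref{GN},
\[
|(m_0,\varphi)|\le C\|\varphi\|^{1-2\mu}\|\nabla\varphi\|^{2\mu},\qquad\text{so}\qquad\eta(t)\le Ct^{-\mu}.
\]
In view of \eqref{grad} and \eqref{shift}, it suffices to show that $t^{2\mu}\E(t)$ is bounded.

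Suppose that it is not. For large $n$, let $T_n$ be the first time at which $t^{2\mu}\E(t)=n^2$, and put $\kappa_n=\E(T_n)^{1/2}=nT_n^{-\mu}$. Then $T_n\to\infty$, and $\kappa_n\to0$ by Theorem \ref{T2}. The choice of $T_n$ gives \eqref{H1}. Condition \eqref{H2} holds because
\[
\eta(T_n)+T_n^{-\beta}\le CT_n^{-\mu}=C\kappa_n/n .
\]
So Proposition \ref{P42} applies. Fix $\delta\in(0,1)$. By \eqref{Fn}, for large $n$,
\[
\int_1^{\delta T_n}\|F\|\dd t\le C\delta^{\frac12-\mu}\kappa_nT_n^{\frac12}.
\]
By \eqref{F}, \eqref{H1}, \eqref{Fn} and \eqref{Q0},
\[
\int_{\delta T_n}^{T_n}\|F\|\dd t\le CT_n^{\frac12}\bigg(\kappa_n^2+\Big(\int_{\delta T_n}^{T_n}\Q\dd t\Big)^{\frac12}+T_n^{-\beta}\bigg)=o\big(\kappa_nT_n^{\frac12}\big).
\]
As $\delta$ is arbitrary, Lemma \ref{L43} gives $T_n^{-1}\int_1^{T_n}\E\dd t=o(\kappa_n^2)$. On the other hand, averaging \eqref{en2} over $s\in(T_n/2,T_n)$ yields
\[
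\kappa_n^2=\E(T_n)\le\frac C{T_n}\int_{T_n/2}^{T_n}\E\dd t+CT_n^{-2\beta}=o(\kappa_n^2).
\]
This contradiction proves \eqref{main3}.
\end{proof}

\appendix

\section{Analytic tools}

The Stokes operator $A$ is the nonnegative self-adjoint operator on $H$ associated with the form $(\nabla z,\nabla\varphi)$ on $V$. Its domain is $V\cap H^2(\Omega)$, and its graph norm is equivalent to the $H^2$ norm \cite{So}.

\begin{lem}[{\cite{DS}}]\label{LA1}
For $f\in H$ and $t>0$, one has $\|e^{-tA}f\|_\infty\le Ct^{-1/2}\|f\|$. Consequently,
\[
\|z\|_\infty^2\le C\|z\|\|Az\|,\qquad z\in D(A).
\]
\end{lem}

\begin{proof}
The first estimate is due to Dan and Shibata for exterior domains. For $\Omega=\R^2$ it is the usual heat estimate. The identity $z=e^{-tA}z+\int_0^te^{-\tau A}Az\dd\tau$ then gives $\|z\|_\infty\le C(t^{-1/2}\|z\|+t^{1/2}\|Az\|)$, and we optimize in $t$.
\end{proof}

The next lemma is a standard capacity argument.

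\begin{lem}\label{LA2}
The space $C^\infty_{c,\sigma}(\R^2\setminus\{0\})$ is dense in $H^1_\sigma$.
\end{lem}

\begin{proof}
It suffices to approximate $\varphi=\nabla^\perp\psi$ with $\psi\in C_c^\infty(\R^2)$. Let $\theta$ be smooth, with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. For small $\eps$, put
\[
\theta_\eps(x)=\theta\Big(\frac{\log|x|}{\log\eps}\Big),\qquad\varphi_\eps=\nabla^\perp\big(\theta_\eps(\psi-\psi(0))\big).
\]
Then $\varphi_\eps=0$ for $|x|\le\eps^2$ and $\varphi_\eps=\varphi$ for $|x|\ge\eps$. In between, $|\varphi_\eps|\le C$ and $|\nabla\varphi_\eps|\le C+C(|x||\log\eps|)^{-1}$. Hence $\|\varphi_\eps-\varphi\|_{H^1}^2\le C\eps^2+C|\log\eps|^{-1}$.
\end{proof}

In the last two lemmas, $K_{\rm BS}(x)=x^\perp/(2\pi|x|^2)$ is the Biot-Savart kernel.

\begin{lem}[{\cite{GW,GGL}}]\label{LA3}
Let $\alpha\in\R$, and let $\omega\in C((0,T);L^1\cap L^\infty)$ solve
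\[
\partial_t\omega+(K_{\rm BS}*\omega)\cdot\nabla\omega=\Delta\omega\quad\text{in }(0,T)\times\R^2 .
\]
If $\sup_{0<t<T}\|\omega(t)\|_1<\infty$, and $\omega(t)\to\alpha\delta_0$ weakly$^*$ in the space of finite measures as $t\to0$, then $\omega=\alpha G$.
\end{lem}

\begin{lem}[{\cite[Section 4]{GW}; see also \cite{GG}}]\label{LA4}
Let $\alpha\in\R$ and $0<\nu<\frac12$. There is a constant $C=C(\alpha,\nu)$ with the following property. Let $0<s<t$, and let $\xi$ be a mild solution on $[s,t]$ of
\[
\partial_t\xi-\Delta\xi+\alpha\dv\big(\Theta\xi+(K_{\rm BS}*\xi)G\big)=0,
\]
with $(1+|x|^2)\xi\in L^\infty(s,t;L^2)$ and $\int\xi(s)\dd x=0$. Then
\[
t^{\frac12}\Big\|\Big(1+\frac{|x|^2}t\Big)\xi(t)\Big\|\le C\Big(\frac st\Big)^\nu s^{\frac12}\Big\|\Big(1+\frac{|x|^2}s\Big)\xi(s)\Big\| .
\]
\end{lem}

In the variables $(\log t,x/\sqrt t)$, this is the decay estimate of \cite{GW} for the linearized semigroup on the zero-mean subspace of the weighted space $L^2(m)$. It holds for $0<\nu<\frac12$ and $m>1+2\nu$, and we take $m=2$. Mild solutions in the stated class are unique by Gronwall's inequality, so they are given by that semigroup.

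\section{Existence of weak solutions}

We apply the usual semi-Galerkin method \cite{AKM,Li}, in the shifted time variable. Let $\varphi_j\in C^\infty_{c,\sigma}(\Omega)$ be linearly independent, with span dense in $V$, and let $V_n={\rm span}\{\varphi_1,\dots,\varphi_n\}$. Choose $v_0^n\in V_n$ converging to $v_0$ in $H$, and fix $T>1$.

For $\tilde v\in C([1,T];V_n)$, let $\rho$ be the transport of $\rho_0$ by the flow of $\tilde u=\alpha\Phi+\tilde v$. This flow preserves $\Omega$ and Lebesgue measure. Define $R$ by \eqref{R}, and let $v\in C^1([1,T];V_n)$ solve the linear system
\[
\big(\rho(\partial_tv+\tilde u\cdot\nabla v+\alpha v\cdot\nabla\Phi)+R+\nabla^\perp k,\varphi\big)+(\nabla v,\nabla\varphi)=0\quad(\varphi\in V_n),\qquad v(1)=v_0^n .
\]
The computation in Lemma \ref{L33} bounds $v$ in $L^\infty(1,T;H)\cap L^2(1,T;V)$, independently of $\tilde v$ and $n$. For fixed $n$, the map $\tilde v\mapsto v$ is continuous and compact on $C([1,T];V_n)$. Schauder's theorem gives a fixed point $v^n$, with density $\rho^n$ and velocity $u^n=\alpha\Phi+v^n$.

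Along a subsequence, $v^n\rightharpoonup v$ in $L^2(1,T;V)$, and $\rho^n(t)\to\rho(t)$ weakly$^*$ for every $t$. The $\rho^n$ are then precompact in $C([1,T];H^{-1}_{\rm loc})$, while the $u^n$ are bounded in $L^2(1,T;H^1_{\rm loc})$. Hence $\rho$ solves the continuity equation on $\R^2$ with velocity $u=\alpha\Phi+v$. By \cite{DL},
\[
\|\rho(t)-1\|_r=\|\rho_0-1\|_r=\|\rho^n(t)-1\|_r ,
\]
so $\rho^n(t)-\rho(t)\to0$ strongly in $L^r$.

The Galerkin equations in the form \eqref{lin} show that $(\rho^nv^n,\varphi_j)$ is equicontinuous in time for each $j$. After a further extraction, $\PP(\rho^nv^n)(t)$ therefore converges weakly for every $t$. The map $z\mapsto\PP(\rho(t)z)$ is injective on $H$, so $v^n(t)$ itself converges weakly in $H$ for every $t$. Together with the bound in $L^2(1,T;V)$ and Rellich's theorem, this gives $v^n\to v$ strongly in $L^2(1,T;L^2_{\rm loc})$.

We can now pass to the limit in \eqref{lin} with $\varphi=\varphi_j$, and extend the result to $\varphi\in V$ by density. Adding the continuity equation tested with $\alpha\Phi\cdot\varphi$ gives \eqref{weak}. A diagonal argument as $T\to\infty$ yields a global weak solution.

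\end{document}
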